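# Smooth Shapes: The Optimal Discrepancy Exponent via Bendlets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how evenly $N$ points in a square can be distributed with respect to all regions with a uniformly $C^\beta$ boundary. For $\beta\ge2$ the least possible discrepancy is $N^{\beta/(4\beta-2)+o(1)}$, even if only convex regions are admitted. For $1<\beta\le2$ it is $N^{1/(\beta+1)+o(1)}$. This closes the polynomial gap between the exponent $1/3$ for all convex sets and the exponent $1/4$ for discs. The lower bound is obtained by applying the bendlet transform of Lessig, Petersen and Schäfer to the point set. The same idea shows that the conjectured bound $O(R^{1/2+\varepsilon})$ in the lattice point problem for curved convex domains fails at every finite order of smoothness.

## 1. Introduction

The area of a region can be estimated by counting the sample points that fall into it. In numerical integration and in imaging, the points are usually fixed in advance, and all that is known about the region is that its boundary is smooth. The worst counting error over a family of regions is called the discrepancy of the point set.

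Two cases are classical. For discs the optimal discrepancy of $N$ points is $N^{1/4+o(1)}$, and for all convex sets it is $N^{1/3+o(1)}$. Regions with $C^\beta$ boundary, $\beta>2$, lie in between. They have infinitely many degrees of freedom, yet they are too rigid for the argument that settles the convex case. To the best of our knowledge, the correct exponent was not known for any such $\beta$. In this paper we show that it is $\beta/(4\beta-2)$.

Our tool comes from image analysis. Lessig, Petersen and Schäfer [11] introduced bendlets, anisotropic wavelets of width $a$ and length $a^\alpha$ that are sheared and then bent along a parabola. They showed that these elements detect curvature when $\alpha<1/2$. For $\alpha=1/\beta$, a bendlet has exactly the size of the bumps that can be added to a $C^\beta$ curve. The discrepancy therefore controls the $L^1$ norm of the bendlet transform of the point set. For straight elements this norm can be very small, as lattices show. We prove that bending prevents this.

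### 1.1 Related Work

Schmidt [15] proved the lower bound $N^{1/3}$ for convex sets by cutting independent caps from a disc. Beck [3] proved the upper bound $N^{1/3}\log^4N$. The exponent $1/4$ for discs, and for similar copies of one convex body, is treated in [2, 12, 13]. Recent work describes how the geometry of one body affects the discrepancy of its homothetic copies [4, 5] and gives the exact order for triangles [16]. These families have finitely many parameters.

For $C^\beta$ boundaries, the bump argument of Bakhvalov [1] and Schmidt gives the lower exponent $1/(\beta+1)$, which discs overtake at $\beta=3$. Jittered sampling with standard chaining gives the upper exponent $(\beta+1)/(4\beta)$. None of these is sharp for $\beta>2$.

Besides bendlets and the bump argument, our lower bound uses the wave envelope estimate of Guth, Wang and Zhang [7] and a positivity argument in the style of Cassels and Montgomery [13]. The upper bound patches together small random lattices, in the spirit of [3]. It also uses rank-one lattices and the Zaremba index [14], and random perturbations of lattice points as in [6].

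### 1.2 Outline and Contribution

Section 2 defines the transform and our point sets, and explains the exponent on a model case. Section 3 contains the main result, Theorem 3.1, and its proof. The main difficulty is to pass from $L^{4/3}$ estimates, which [7] provides, to an $L^1$ estimate for point sets that may cluster arbitrarily. Section 4 treats lattice points in dilates of a fixed body.

## 2. Construction

Let $\square=[-\frac12,\frac12]^2$. We write $B(z,r)$ for closed discs, $\zeta=(\xi,\tau)$ for frequencies, and $e(t)=e^{2\pi it}$. The spectrum of a function is the support of its Fourier transform. Implied constants may depend on $\beta$, $L$ and small auxiliary exponents, but never on $N$, the point set, or a scale.

**Definition 2.1.** For $\beta>1$, let $\mathcal C^\beta(L)$ be the family of compact sets $C\subset\square$ bounded by a simple closed curve of length at most $L$ whose arclength parametrization has $C^\beta$ norm at most $L$. For a multiset $P$ of $N$ points in $\square$, put
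$$D_\beta(P)=\sup_{C\in\mathcal C^\beta(L)}\big|\#(P\cap C)-N|C|\big|.$$

Throughout,
$$\alpha=\frac1\beta,\qquad \gamma=\frac1{\beta+1}\ \ (1<\beta\le2),\qquad \gamma=\frac{\beta}{4\beta-2}\ \ (\beta\ge2).$$

### 2.1 The bendlet transform of a point set

Fix an even $\phi\in C_c^\infty(-1,1)$ with $\phi\ge0$ and $\hat\phi>0$, for instance a Gaussian times the autocorrelation of a bump. Let $\psi=\phi'$.

**Definition 2.2.** For $0<a\le1$ put $h=h_a=a^\alpha$ and
$$\Psi_{a,s,b}(x,y)=\phi\Big(\frac xh\Big)\,\psi\Big(\frac{y-sx-bx^2}{a}\Big).$$
The *bendlet transform* of a function or measure $\sigma$ is
$$\mathcal B_a\sigma(z,s,b,1)=\int\Psi_{a,s,b}(\cdot-z)\,d\sigma,\qquad z\in\mathbb R^2,\ |s|\le10,\ b\in[1,2].$$
We define $\mathcal B_a\sigma(z,s,b,-1)$ by exchanging the coordinates. The transform $\mathcal B_a^+$ is obtained by replacing $\psi$ with $\phi$.

Up to normalization and parameter ranges, this is the cone-adapted transform of [11]. Norms are taken over all parameters except $a$.

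The *shadow* of a set consists of the parameters for which the support of the element meets that set. A point has a shadow of measure $\lesssim ah$. A disc of radius $r\ge a$ has a shadow of measure $\lesssim r(h+r)$.

Plancherel's theorem in $s$ gives
$$\int_{\mathbb R}|\hat\Psi_{a,s,b}(\zeta)|^2\,ds=a^3h\,\|\phi\|_2^2\,\frac{|\hat\psi(a\tau)|^2}{|a\tau|}.\tag{1}$$
For $|\xi|\ge30|\tau|$ and $|s|\le10$, integration by parts gives $|\hat\Psi_{a,s,b}(\zeta)|\lesssim ah(h|\xi|)^{-2}$. Hence
$$M_a(\zeta):=\int_1^2\!\!\int_{-10}^{10}|\hat\Psi_{a,s,b}(\zeta)|^2\,ds\,db\lesssim a^3h\,(1+a^2|\zeta|^2)^{-2}.$$
For a positive measure $\sigma$, put $E_a(\sigma)=\int\sigma(B(z,a))\,d\sigma(z)$. The inverse Fourier transform of $(1+|\zeta|^2)^{-2}$ is bounded and decays exponentially. It follows that
$$\|\mathcal B_ag\|_2^2\lesssim a^3h\|g\|_2^2,\qquad \|\mathcal B_a\sigma\|_2^2\lesssim ah\,E_a(\sigma).\tag{2}$$

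Finally, fix a smooth $0\le\chi\le1$ that is supported in $B(0,10^{-3})$ and equals $1$ near the origin. To $P$ we associate
$$\mu=\sum_{p\in P}\chi(p)\delta_p,\qquad \nu=\mu-N\chi\,dz.$$

### 2.2 Heuristic derivation of the exponent

The following computation is not used in the proof. Let $P$ be a square lattice and $\beta>2$. Its dual lattice has about $1/(Na^2)$ frequencies of size $1/a$. The normal of a bendlet turns through an angle $h$, so the bendlet resonates with about $h/(Na^2)$ of them. By stationary phase, each resonance contributes
$$\lambda_a:=Na^{3/2}.$$
When $Na^2=h$, a typical coefficient thus has size $\lambda_a$. A $C^\beta$ curve can collect $1/h$ such coefficients with the same sign, which gives $\lambda_a/h=N^\gamma$.

### 2.3 Patched lattices

Let $N=pm^2$, where $p$ is prime and $m\approx N^\gamma$. Put $\beta_0=\min(\beta,2)$ and $d=m^{1-\beta_0}$. Then $p\approx m^{\beta-1}$ for $\beta\le2$ and $p\approx m^{2-2/\beta}$ for $\beta\ge2$. In both cases $pd\gtrsim1$.

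Divide $\square$ into $m^2$ equal square cells $Q$, and identify each with the unit torus. In $Q$ place the points
$$(j/p,\ jc_Q/p)+d\,X_{Q,j}\pmod 1,\qquad j=1,\dots,p.$$
The $X_{Q,j}$ are independent and have a fixed smooth radial density supported in $B(0,1)$.

It remains to choose the $c_Q$. Let $\Lambda_Q=\{k\in\mathbb Z^2:k_1+c_Qk_2\equiv0 \bmod p\}$ and
$$t_Q(s)=\max\Big(1,\ \max_{k\in\Lambda_Q\setminus0}\frac{p}{(1+|k_2|)(1+|k_1+sk_2|)}\Big).$$
For $t\ge1$, the fraction exceeds $t$ for $O(pt^{-1}\log p)$ nonzero vectors $k\in\mathbb Z^2$, none of which lies in $p\mathbb Z^2$. If $c_Q$ is uniform in $\{1,\dots,p-1\}$, each of them belongs to $\Lambda_Q$ with probability at most $1/(p-1)$. Therefore
$$\mathbb P(t_Q(s)>t)\lesssim t^{-1}\log p.\tag{3}$$
We choose the $c_Q$ independently, conditioned on $t_Q(0)\le C\log p$ with $C$ large. Then (3) remains valid, and the construction is symmetric in the two coordinates.

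For bounded $s$, both $1+|k_1|$ and $1+|k_2|$ are at most a constant times $(1+|k_2|)(1+|k_1+sk_2|)$. Hence
$$t_Q(s)\lesssim(p\log p)^{1/2}.\tag{4}$$

## 3. The Discrepancy Result

**Theorem 3.1.** *Let $\beta>1$, let $L$ be sufficiently large in terms of $\beta$, and let $N\ge2$.*

1. *There is an $N$-point set $P$ with $D_\beta(P)\lesssim N^\gamma\log^4N$.*
2. *Every $N$-point set $P$ satisfies*
   - *(a) $D_\beta(P)\gtrsim N^\gamma$ if $\beta\le2$;*
   - *(b) $D_\beta(P)\gtrsim_\varepsilon N^{\gamma-\varepsilon}$ for every $\varepsilon>0$ if $\beta>2$.*

*For $\beta\ge2$, the lower bounds hold already for the convex members of $\mathcal C^\beta(L)$ with positive curvature.*

The following table compares $\gamma$ with the exponents from Section 1.1.

| $\beta$ | bumps or discs | $\gamma$ | jittered sampling |
|---|---|---|---|
| $5/2$ | $2/7$ | $5/16$ | $7/20$ |
| $3$ | $1/4$ | $3/10$ | $1/3$ |
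| $4$ | $1/4$ | $2/7$ | $5/16$ |

*Proof.*

### Part 1.

By Bertrand's postulate, a fixed proportion of any large $N$ has the form $pm^2$ of Section 2.3. Discrepancy is subadditive under unions, so iterating on the remainder reduces us to $N=pm^2$.

The boundary of $C\in\mathcal C^\beta(L)$ consists of $O(1)$ graphs over the axes, each of bounded $C^\beta$ norm. By counting winding numbers, $1_C$ is a signed sum of $O(1)$ indicators of sets
$$S(J,g)=\{(x,y)\in\square:x\in J,\ y\le g(x)\},\qquad J\text{ an interval},\quad\|g\|_{C^\beta}\lesssim1,$$
and of their transposes. This identity holds off $O(1)$ graphs and segments, which lie in arbitrarily thin differences of such sets. It thus suffices to bound the discrepancy of all $S(J,g)$ with probability $1-o(1)$.

**One cell.** Fix the $c_Q$. In cell coordinates, $S\cap Q=\{x\in J_Q,\ y\le G(x)\}$, where $G$ is the rescaled $g$ clipped to $[0,1]$.

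Let $x_Q$ be the abscissa of the left edge of $Q$, let $s_Q=g'(x_Q)$, and let $G_0$ be the clipped tangent at $x_Q$. Before clipping, the two functions differ by $O(d)$ in $C^1$. So $G-G_0$ has supremum and total variation $O(d)$. The function $G_0$ has at most three linear pieces, with slopes $0$ and $s_Q$. Integrating in $y$ and then by parts in $x$, we get
$$|\widehat{1_{S\cap Q}}(k)|\lesssim\sum_{s\in\{0,s_Q\}}\frac{1+d|k|}{(1+|k_2|)(1+|k_1+sk_2|)}.$$

In the coordinates $(k_2,k_1+sk_2)$, a box with sides $b_1,b_2$ contains at most one point of $\Lambda_Q$ if $(1+b_1)(1+b_2)<p/t_Q(s)$. Thus there are $O(B_1B_2t_Q(s)/p)$ nonzero points with $1+|k_2|\approx B_1$ and $1+|k_1+sk_2|\approx B_2$.

The expected count is $p$ times the sum of the Fourier coefficients over $\Lambda_Q$, damped by a rapidly decreasing function of $dk$. Summing over dyadic $B_1,B_2$ yields
$$\big|\mathbb E\#(P\cap S\cap Q)-N|S\cap Q|\big|\lesssim\big(t_Q(0)+t_Q(s_Q)\big)\log^2N.\tag{5}$$
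The term $t_Q(s_Q)$ is needed only if the graph meets $Q$. The error vanishes unless $Q$ is one of the $O(m)$ cells meeting $\partial S$.

**All cells.** Bounded subsets of $C^\kappa$ on an interval have $v$-nets in the supremum norm of cardinality $\exp(O(v^{-1/\kappa}))$, by [10].

For dyadic $t\ge2$ in the range (4), approximate $g$ within $1/m$ by a net element $g_1$, and $g'$ within $t/p$ by a net element $g_2$. There are $\exp(O(H_t))$ pairs $(g_1,g_2)$, where
$$H_t=m^{1/\beta}+(p/t)^{1/(\beta-1)}.$$
By (4) and the size of $p$, we have $tH_t\lesssim m\log N$ in both ranges of $\beta$.

If $t_Q(s_Q)>t$, the maximizing $k$ has $|k_2|<p/t$, and so $t_Q(g_2(x_Q))>t/2$. For a fixed pair, these events are independent and concern $O(m)$ cells near the graph of $g_1$. By (3), Chernoff's inequality and a union bound, with probability $1-o(1)$ at most $O(mt^{-1}\log N+H_t)$ of them occur, for every pair and every $t$.

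Fix such a choice of the $c_Q$. Then $\sum t_Q(s_Q)\lesssim m\log^2N$ along every graph, and (5) gives
$$\big|\mathbb E\#(P\cap S)-N|S|\big|\lesssim B_0:=m\log^4N.\tag{6}$$

**Fluctuations.** Let $Y(S)=\#(P\cap S)-\mathbb E\#(P\cap S)$ and $v_0=d/m$. A point contributes to the variance of $Y(S)$ only if its cell meets $\partial S$ and it lands within $O(v_0)$ of $\partial S$ or of the cell boundary. Applying (5) to these strips gives $\operatorname{Var}Y(S)\lesssim Nv_0+B_0$. By (6), the variance of $Y(S(J,g))-Y(S(J,\tilde g))$ is $O(N\|g-\tilde g\|_\infty+B_0)$.

Restrict the endpoints of $J$ to a grid of mesh $1/N$. Chain through $v$-nets, with $v$ halving from $v_0$ down to about $m/N$. By Bernstein's inequality, with probability $1-o(1)$ the initial terms and all increments at level $v$ are
$$\lesssim\big((Nv+B_0)v^{-1/\beta}\big)^{1/2}+v^{-1/\beta}\lesssim m\log^2N.$$
Here we used $Nv_0^{1-1/\beta}\approx m^2$ and $(N/m)^{1/\beta}\lesssim m$. Every $S$ lies between two sets of the last net whose areas differ by $O(m/N)$. There are $O(\log N)$ levels, so (6) completes Part 1.

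### Part 2. (a)

Let $\Gamma$ be a smooth radial convex function that vanishes on $B(0,\frac18)$, has positive definite Hessian elsewhere, and exceeds $100$ for $|z|\ge\frac12$. Put
$$C_g=\{(x,y)\in B(0,\tfrac12):g(x)-y+\Gamma(x,y)\le0\}.$$
Let $D=D_\beta(P)$, with the supremum restricted to positively curved convex sets if $\beta\ge2$.

**Lemma 3.2.** *For $0<a\le1$ we have $\|\mathcal B_a\nu\|_1+\|\mathcal B^+_a\nu\|_1\lesssim hD$.*

*Proof.* We treat $\mathcal B_a$ on the first cone. The other cases are identical. Parametrize the elements by $z_1$ and the parabola $q(x)=z_2+s(x-z_1)+b(x-z_1)^2$. This preserves measure, and only a bounded set of parabolas contributes, all with $|q'|\le20$ on $[-\frac12,\frac12]$. It suffices to show, for each of them,
$$\int\Big|\int\phi\Big(\frac{x-z_1}h\Big)\psi\Big(\frac{y-q(x)}a\Big)d\nu\Big|\,dz_1\lesssim hD.\tag{7}$$

Let $\epsilon(z_1)$ be the sign of the inner integral, and set
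$$H(x,Y)=\chi(x,q(x)+aY)\,\psi(Y)\,\frac1h\int\epsilon(z_1)\phi\Big(\frac{x-z_1}h\Big)dz_1.$$
Then $|\partial_x^j\partial_Y^kH|\lesssim h^{-j}$. For a small constant $c_0$, the equation $Y+c_0H(x,Y)=t$ has a unique solution $Y=t+y_t(x)$. It satisfies $|y_t^{(j)}|\lesssim c_0h^{-j}$, and $y_t(x)=0$ whenever $H(x,t)=0$. Since $a=h^\beta$, we get $\|ay_t\|_{C^\beta}\lesssim c_0$. Moreover,
$$c_0H\Big(x,\frac{y-q(x)}a\Big)=\int_{-1}^1\big(1_{C_{q+at+ay_t}}-1_{C_{q+at}}\big)(x,y)\,dt.\tag{8}$$

The two sets differ only if the graph of $q+at$ meets $\operatorname{supp}\chi$. In that case the convex function defining $C_{q+at}$ is below $-\frac1{10}$ at $(0,\frac18)$ and positive on $|z|=\frac12$. Its zero set is therefore uniformly smooth and positively curved. Both sets belong to $\mathcal C^\beta(L)$, and both are convex with positive curvature if $\beta\ge2$. Integrating (8) against $\sum_p\delta_p-N\,dz$ proves (7). ∎

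Let $\Omega$ be the set of parameters with $z$ in a small fixed disc about $0$. For small $a$ we have $\mathcal B_a^+(N\chi)\approx Nah$ on $\Omega$. If $Nah$ is a small constant, the shadow of $P$ covers at most half of $\Omega$. Lemma 3.2 then gives $D\gtrsim Na\approx N^{1/(\beta+1)}$, which proves (a).

### Part 2. (b)

Now $\alpha<\frac12$. The last bound holds for every $\beta$, so we may assume that $N$ is large. Fix a small $\eta>0$ and put $\delta=\eta(1-2\alpha)/20$. Define
$$U_a(g)=\frac{\|\mathcal B_ag\|_{4/3}^{4/3}}{h\,\lambda_a^{1/3}}.$$
Steps 1 and 2 bound the clustering of $P$ in terms of these quantities. Steps 3 and 4 use this to bound them by $D$.

**Step 1. A duality estimate.** Identify $(t,s,b)\in\mathbb R^3$ with $q(x)=t+sx+bx^2$. We use the following result.

**Wave envelope estimate** [7, Theorem 1.3]. *Let $a\le h^2\le1$. Let $V_j$ be Schwartz functions on $\mathbb R^3$ whose spectra consist of points $\tau(1,x,x^2)+(0,0,O(1))$ with $|\tau|\approx1/a$, $|x|\le h$ and $|x-ja^{1/2}|\lesssim a^{1/2}$. Then, for every $\varepsilon>0$,*
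$$\Big\|\sum_jV_j\Big\|_4^4\lesssim a^{-\varepsilon}\sum_r\sum_I\sum_{\mathcal E}r^{-3}\Big(\int_{\mathcal E}\sum_{ja^{1/2}\in I}|V_j|^2\Big)^2.\tag{9}$$
*Here $r$ is dyadic with $a^{1/2}\lesssim r\lesssim h$. The intervals $I$ have length $r$ and centers $x_I$, and partition the line. The sets $\mathcal E$ tile $\mathbb R^3$ by translates of $\{|q(x_I)|\le r^2,\ |q'(x_I)|\le r,\ |b|\le1\}$.*

This is the cited theorem with $R=h^2/a$, after a linear change of variables and a splitting into $O(1)$ pieces.

Write $v_\theta=(\cos\theta,\sin\theta)$. An *$(r,\theta)$-rectangle* has length $r$ in the direction $v_\theta$ and width $r^2$.

**Lemma 3.3.** *Let $a^{1/2}\le\vartheta\le1$ and $F=\int_0^{2\pi}F_\theta\,d\theta$, where the $F_\theta$ form a bounded family of Schwartz functions with spectra in $\{a|\zeta|\approx1,\ a|\zeta\cdot v_\theta|\lesssim\vartheta\}$. Suppose that*
$$\vartheta\|F_\theta\|_\infty\le K,\qquad\vartheta\int_T|F_\theta|^2\le K^2r^2\tag{10}$$
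*for all $\theta$ and all $(r,\theta)$-rectangles $T$ with $\vartheta\le r\le h$. Then every $g\in L^2$ satisfies*
$$|\langle g,F\rangle|^4\lesssim a^{-\delta}\,Na^{-9/2}\,U_a(g)^3K^2\|F\|_2^2.$$

*Proof.* The hypotheses survive convolution with kernels of bounded $L^1$ norm. By splitting $F$ and using symmetry, we may assume $|\xi|\le2|\tau|$ on all spectra. We then use only the first cone.

On this frequency region, the part of (1) with $|s|>10$ is negligible together with all its derivatives, by nonstationary phase. Hence $M_a/(a^3h)$, as a function of $a\zeta$, converges smoothly to a positive function as $a\to0$. It is also smooth and positive for every $a$. So $F=(a^3h)^{-1}\mathcal B_a^*\mathcal B_a\tilde F$, where $\tilde F$ is the convolution of $F$ with a kernel of bounded $L^1$ norm. By Hölder's inequality it suffices to prove
$$\|\mathcal B_a\tilde F\|_4^4\lesssim a^{6-\delta}hK^2\|F\|_2^2.\tag{11}$$

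Put $f(x,y)=\int\psi(v)\tilde F(x,y+av)\,dv$. Then $f=\int f_\theta\,d\theta$ again satisfies (10), up to constants. For $z_1=0$ the transform $\mathcal B_a\tilde F$ equals $aV$, where
$$V(q)=\int\phi(x/h)f(x,q(x))\,dx.$$
We claim that
$$\int_1^2\!\!\iint|V|^4\,dt\,ds\,db\lesssim a^{2-\delta}K^2\int_{|x|\le h}|f|^2.\tag{12}$$
Translating this estimate and integrating over $z_1$ gives (11).

Fix a Schwartz function $\rho\ge0$ with $\rho\ge1$ on $[-2,2]$ and spectrum in $[-1,1]$. Split $\phi(x/h)$ into smooth pieces $\phi_j$ at scale $a^{1/2}$, and let $V_j=\rho(b)\int\phi_j(x)f(x,q(x))\,dx$. Then (9) applies.

For fixed $b$, Plancherel's theorem gives
$$\iint\Big|\int G(x,q(x))\,dx\Big|^2dt\,ds=\int|\hat G(\zeta)|^2\frac{d\zeta}{|\tau|}.\tag{13}$$
Thus, for each $r$, the inner integrals in (9) add up to $O(a\int_{|x|\le h}|f|^2)$. To prove (12), it remains to bound each of them by $a^{1-O(\varepsilon)}K^2r^3$, where $\varepsilon\ll\delta$.

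Fix $I$ and $\mathcal E$, and put $r'=a^{-\varepsilon}r$. Call an error negligible if it is $O(a^MK)$ for every $M$. The range $|b|>a^{-\varepsilon}$ is negligible by the decay of $\rho$. On the rest of $\mathcal E$ we have $q'(x)=s_0+O(r')$ for $x$ within $O(r)$ of $I$, with a fixed slope $s_0$.

Frequencies with $|\xi+s_0\tau|\ge Cr'/a$ contribute negligibly. Indeed, the phase $\xi x+\tau q(x)$ then has derivative $\gtrsim a^{-1/2-\varepsilon}$ and second derivative $O(a^{-1-\varepsilon})$ on an interval of length $O(a^{1/2})$. We may therefore assume that $s_0$ is bounded and replace $f$ by $f^*=\int^*f_\theta\,d\theta$. The star restricts to directions within $O(r'+\vartheta)$ of the line of slope $s_0$.

All relevant arcs lie in one rectangle $T'$ of slope $s_0$ and size $O(r')\times O(r'^2)$. The function $f^*$ is reproduced by a vertical Schwartz kernel of width $a$ with spectrum in $|\tau|\approx1/a$. Since $r'^2\ge a^{1-2\varepsilon}$, we may cut $f^*$ off to $2T'$ before applying this kernel, at a negligible cost. By (13), the integral in question is then $\lesssim a\int_{2T'}|f^*|^2$, plus negligible terms.

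Choose a Schwartz function $\rho_{T'}$ adapted to $T'$ that is at least $1$ on $2T'$ and has spectrum in a small multiple of the dual rectangle. As $r',\vartheta\ge a^{1/2}$, the spectrum of $\rho_{T'}f_\theta$ still lies in $\{a|\zeta|\approx1,\ a|\zeta\cdot v_\theta|\lesssim\vartheta\}$. Each frequency thus occurs for a set of $\theta$ of measure $O(\vartheta)$. Hence
$$\int_{2T'}|f^*|^2\lesssim\vartheta\int^*\|\rho_{T'}f_\theta\|_2^2\,d\theta\lesssim a^{-O(\varepsilon)}K^2r^3.$$
If $r<\vartheta$, the last step follows from the first bound in (10). If $r\ge\vartheta$, it follows from the second, because each translate of $T'$ is covered by $O(a^{-3\varepsilon})$ of the $(r,\theta)$-rectangles. ∎

**Step 2. Clusters.** Put $\Theta(u)=C_1Nu^{2-\delta}$. Let $\Delta_u$ be a smooth radial Fourier multiplier at scale $1/u$, equal to $1$ for $1/A\le u|\zeta|\le2$ and supported in $1/(2A)\le u|\zeta|\le4$. The large constants $C_1$ and $A=A(\delta)$ are chosen in the next proof.

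**Lemma 3.4.** *Let $u\le1$ be dyadic, $n\ge\Theta(u)$ and $\kappa\ge1$. Let $Z$ be a $u$-separated set such that, for $z\in Z$ and dyadic $\varrho\ge u$,*
$$\mu(B(z,u))\ge n,\qquad\mu(B(z,\varrho))\le\Theta(\varrho)+2n(\varrho/u)^{1/2}.\tag{14}$$
*Suppose that each dyadic square of side $r\in[u,h_u]$ contains at most $2\kappa r/u$ points of $Z$. Then*
$$n^2\#Z\lesssim u^{-\delta}Nu^{1/2}\,U_u(\Delta_u\nu)\,\max\big(1,n\kappa^{1/2}/\lambda_u\big)^{2/3}.$$

*Proof.* Put $\ell=\min(un/\Theta(u),u^{1/2})\ge u$ and $\vartheta=u/\ell$. Let $\varphi$ be a real Schwartz function with $\hat\varphi=1$ on $[-1,1]$, and let $\varphi_A=A^{-1}\varphi(\cdot/A)$. Define
$$k(x,y)=\rho(x/\ell)\,(\rho-\rho*\varphi_A)(y/u),\qquad\omega(x,y)=\Big(1+\frac{|x|}\ell+\frac{|y|}{Au}\Big)^{-10}.$$
The spectrum of $k$ lies in $\{u|\xi|\le\vartheta,\ 1/A\le u|\tau|\le1\}$. With constants independent of $A$ and $C_1$, we have
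$$k\ge1_{B(0,u)}-CA^{-1}\omega,\qquad N\|k\|_1\lesssim N\ell u\le n/C_1.\tag{15}$$
Let $k_\theta$ and $\omega_\theta$ denote the rotations by $\theta$.

Let $l_1\le l_2$ be the numbers $\ell$ and $Au$ in increasing order. The angular mean of $\omega_\theta(z)$ is $\lesssim\min(1,l_1/|z|)(1+|z|/l_2)^{-8}$. Summing (14) over dyadic annuli gives, for $z\in Z$,
$$\int_0^{2\pi}\!\!\int\omega_\theta(\cdot-z)\,d\mu\,d\theta\lesssim\frac{l_1}{l_2}\Theta(l_2)+n\Big(\frac{l_1}u\Big)^{1/2}\lesssim nA^{1-\delta}.$$
These constants are also independent of $A$ and $C_1$.

Similarly, let $\vartheta\le r\le h_u$. A point at distance $\varrho$ from $z$ lies in a fixed dilate of the $(r,\theta)$-rectangle centered at $z$ for a proportion $O(r^2/\varrho)$ of the angles. On average, this dilate thus contains $O(\kappa r^2u^{-1}\log(2/u))$ points of $Z$.

By Markov's inequality, each $z\in Z$ has a set of good angles of measure at least $\pi$ for which

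- $\int\omega_\theta(\cdot-z)\,d\mu\lesssim nA^{1-\delta}$, and
- these rectangles contain $O(\kappa r^2u^{-1}\log^2(2/u))$ points of $Z$, for all $r$.

Let $Z_\theta$ be the set of points for which $\theta$ is good, and put
$$F_\theta=\frac n{u^2}\sum_{z\in Z_\theta}k_\theta(\cdot-z),\qquad F=\int_0^{2\pi}F_\theta\,d\theta,\qquad Y=\frac{n^2\#Z}{u^2}.$$
For $A$ and $C_1$ large, (15) gives $\int k_\theta(\cdot-z)\,d\nu\ge n/2$ for $z\in Z_\theta$. Hence $\langle\Delta_u\nu,F\rangle=\int F\,d\nu\gtrsim Y$.

The discs $B(z,u)$ have bounded overlap and mass at least $n$. By the first property of good angles, each $\ell\times u$ rectangle in direction $v_\theta$ therefore contains $O(1)$ points of $Z_\theta$. So $|F_\theta|\lesssim n/u^2$. The angular orthogonality used in Lemma 3.3 now yields
$$\|F\|_2^2\lesssim\vartheta\int\|F_\theta\|_2^2\,d\theta\lesssim\vartheta\,\frac{n^2}{u^4}\,\ell u\,\#Z=Y.$$

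Since $\ell\le r$ and $u\le r^2$, the second property gives $\vartheta\int_T|F_\theta|^2\lesssim n^2\kappa u^{-3}r^2\log^2(2/u)$ for every $(r,\theta)$-rectangle $T$. Also $\vartheta n/u^2=\max(\Theta(u)u^{-2},nu^{-3/2})$. Thus (10) holds with
$$K\approx u^{-\delta}N\max(1,n\kappa^{1/2}/\lambda_u).$$
Lemma 3.3 gives $Y^3\lesssim u^{-\delta}Nu^{-9/2}U_u(\Delta_u\nu)^3K^2$, which is the claim. ∎

**Step 3. Decomposition of the point set.** Let $w\approx N^{-2\gamma}$ be dyadic. Then $Nw^2\approx h_w$ and $w\ge1/N$. Let $U$ be the maximum of $U_a(\Delta_a\nu)$ over dyadic $a\in[w,1]$, which is finite. Fix such an $a$, and a dyadic $a'\approx N^\eta a$.

Call $p\in P$ *crowded* if $\mu(B(p,u))\ge\Theta(u)$ for some dyadic $u\ge a'$. Necessarily $u<1$. Among these $u$, choose one that maximizes $u^{-1/2}\mu(B(p,u))$. Then choose $n=2^j\Theta(u)$, $j\ge0$, with $n\le\mu(B(p,u))<2n$. By maximality, $p$ satisfies (14) and
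$$\mu(B(p,a'))\le3n(a'/u)^{1/2}.\tag{16}$$

For each pair $(u,n)$, take a maximal $u$-separated subset $Z$ of the corresponding points. Assign each of these points to an element of $Z$ within distance $u$.

Next let $\kappa$ run down through the powers of two, from above $N$ to $1$. As long as some dyadic square of side $r\in[u,h_u]$ contains at least $\kappa r/u$ remaining points of $Z$, move these points to a set $Z_\kappa$. This partitions $Z$. Each $Z_\kappa$ satisfies the hypotheses of Lemma 3.4, because stage $2\kappa$ was completed before it.

Let $\sigma$ be the part of $\mu$ assigned to $Z_\kappa$. There are $O(\log^3N)$ such parts in all. Put $W=n^2\#Z_\kappa$ and $\Lambda=n\kappa^{1/2}$. By (16),
$$E_a(\sigma)\lesssim(a'/u)^{1/2}W.\tag{17}$$
The sides of the squares selected at stage $\kappa$ add up to at most $uW/\Lambda^2$. Hence, at scale $a$,
$$|\text{shadow of }\operatorname{supp}\sigma|\lesssim h_u\,uW/\Lambda^2.\tag{18}$$

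Call $\sigma$ *light* if $\Lambda\le\lambda_u$, and *heavy* otherwise. Write $\mu=\mu_0+\mu_1+\mu_2$, where $\mu_0$ comes from the uncrowded points, $\mu_1$ from the light parts, and $\mu_2$ from the heavy parts.

For the light parts, Lemma 3.4 and (17) give
$$E_a(\mu_1)\lesssim N^\eta\cdot Na^{1/2}U.\tag{19}$$

For a heavy part, Lemma 3.4 reads
$$uW\Lambda^{-2/3}\lesssim N^\delta\lambda_u^{1/3}U.\tag{20}$$
By Hölder's inequality, (2), (17) and (18),
$$U_a(\sigma)\lesssim\frac{(ah_aW)^{2/3}(h_uuW\Lambda^{-2})^{1/3}}{h_a\lambda_a^{1/3}}\lesssim N^\delta\Big(\frac au\Big)^{(1-2\alpha)/6}U.$$
The exponent is positive precisely because $\alpha<\frac12$, and we have $a/u\lesssim N^{-\eta}$. The operator $\Delta_a$ commutes with $\mathcal B_a$ and is bounded on every $L^p$. Summing over the heavy parts therefore gives
$$U_a(\Delta_a\mu_2)\lesssim N^{-\delta}U.\tag{21}$$

Finally, (18), (20) and $\Lambda>\lambda_u$ bound the shadow of a heavy part by $N^\delta Uh_u/\lambda_u$. Since $h_u/\lambda_u\le h_w/\lambda_w\approx w^{1/2}$, we obtain
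$$|\text{shadow of }\operatorname{supp}\mu_2|\lesssim N^\eta w^{1/2}U.\tag{22}$$

**Step 4. From $L^{4/3}$ to $L^1$.** Let $F=\Delta_a(\mu_0-N\chi)$. Every disc of radius $a$ has $\mu_0$-mass at most $\Theta(a')$, so $\|F\|_\infty\lesssim N^{1+3\eta}$. Moreover,
$$\|F\|_2^2\le|\langle\Delta_a(\nu-\mu_2),F\rangle|+\|\Delta_a\mu_1\|_2\|F\|_2.$$
To the first term we apply Lemma 3.3 with $\vartheta=1$ and $F_\theta=F/2\pi$, using $U_a(\Delta_a(\nu-\mu_2))\lesssim U$. For the second we use $\|\Delta_a\mu_1\|_2^2\lesssim a^{-2}E_a(\mu_1)$ and (19). The result is
$$\|F\|_2^2+\|\Delta_a\mu_1\|_2^2\lesssim N^{3\eta}\cdot Na^{-3/2}U.$$

Write $G=\mathcal B_a\Delta_a\nu=G_1+G_2$ with $G_2=\mathcal B_a\Delta_a\mu_2$. By (2) we have $\|G_1\|_2^2\lesssim N^{3\eta}h\lambda_aU$, and by Lemma 3.2 we have $\|G\|_1\lesssim hD$. Pointwise,
$$|G|^{4/3}\lesssim|G_2|^{4/3}+|G|^{2/3}|G_1|^{2/3}.$$
Hölder's inequality and (21) now give
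$$U_a(\Delta_a\nu)\lesssim N^{-\delta}U+N^\eta D^{2/3}U^{1/3}.$$
Taking the maximum over $a$ and absorbing the first term, we conclude that
$$U\lesssim N^{2\eta}D.\tag{23}$$

**Step 5. Conclusion.** Suppose that $D\le N^{\gamma-5\eta}$. Then $w^{1/2}U\lesssim N^{-3\eta}$ by (23). Consider the decomposition at $a=w$.

- An uncrowded point has weight $\chi(p)\le\Theta(a')\lesssim N^{3\eta}h_w$, which is $o(1)$ for small $\eta$. So $\mu_0$ has mass $o(N)$.
- By the Cauchy–Schwarz inequality and (19), $\mu_1$ has mass at most $(NE_w(\mu_1))^{1/2}=o(N)$.
- By (22), the shadow of $\operatorname{supp}\mu_2$ has measure $o(1)$.

The first two statements give $\|\mathcal B_w^+(\mu_0+\mu_1)\|_1=o(Nwh_w)$. Integrating over the part of $\Omega$ outside the shadow, we get $\|\mathcal B_w^+\nu\|_1\gtrsim Nwh_w$. Lemma 3.2 then yields $D\gtrsim Nw\approx N^{1-2\gamma}\ge N^\gamma$, a contradiction for large $N$. Since $\eta$ was arbitrarily small, the theorem follows. ∎

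## 4. Lattice Points in a Fixed Body

For a planar convex body $C$, let $E_C(R)=\#(RC\cap\mathbb Z^2)-R^2|C|$. For smooth boundaries of positive curvature it is conjectured that $E_C(R)=O(R^{1/2+\varepsilon})$, see [8]. Jarník [9] showed that the exponent $2/3$ cannot be lowered uniformly when only the curvature is controlled.

Theorem 3.1, applied to a grid, gives an analogue of Jarník's result for every $\beta>2$, with a body that depends on $R$. For the lattice, (7) also produces a single body.

**Theorem 4.1.** *For every integer $k\ge3$ there is a convex body $C$ with $C^k$ boundary of positive curvature and with the origin in its interior such that*
$$\limsup_{R\to\infty}R^{-\theta}|E_C(R)|=\infty\qquad\text{for all }\theta<\frac k{2k-1}.$$

*Proof.* Let $R$ run through the multiples of $8$. Translating a body by $(0,-\frac18)$ then leaves $E_C(R)$ unchanged. It thus suffices to find a body $C_g$ with the stated growth, where $g$ lies in a small ball of $C^k[-\frac12,\frac12]$ about $x^2$.

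If there is none, Baire's theorem gives $\theta<k/(2k-1)$ and $M$ such that $|E_{C_g}(R)|\le MR^\theta$ for all $R$ and for a dense set of $g$ in some smaller open ball. As $C_g$ is monotone in $g$, the bound extends to that whole ball. Choose a polynomial $g_0$ in it.

Put $K=R^{1/(2k-1)}$, $a=1/(RK)$ and $h=a^{1/k}=K^{-2}$. The proof of (7) applies to the lattice $R^{-1}\mathbb Z^2$ with density $N=R^2$ and with $q=g_0+t$, $0\le t\le1/R$. If $c_0$ is small and $R$ is large, it uses only bodies from our ball. For $z_1$ in a small fixed interval $I$ about $0$, the cutoff $\chi$ equals $1$ on the element, and the element has integral zero. Hence
$$\int_I\Big|\sum_{(x,y)\in R^{-1}\mathbb Z^2}\phi\Big(\frac{x-z_1}h\Big)\psi\Big(\frac{y-g_0(x)-t}a\Big)\Big|\,dz_1\lesssim hR^\theta.\tag{24}$$

The sum is $1/R$-periodic in $t$. By Poisson summation, its $m$-th Fourier coefficient has modulus
$$\frac{|\hat\psi(m/K)|}K\,\Big|\sum_{j\in\mathbb Z}R\int\phi\Big(\frac{x-z_1}h\Big)e\big(R(mg_0(x)-jx)\big)\,dx\Big|.$$

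Let $j/m$ be a reduced fraction with $K\le m\le2K$. Let $z_1$ lie within a small multiple of $h$ of the point where $g_0'=j/m$. Since $Rmh^2\to\infty$, stationary phase shows that the $j$-th term has size $\approx(R/K)^{1/2}$. Since $mh\to0$ and $Rh$ is a positive power of $R$, the other terms are nonstationary and their sum is negligible.

There are $\gtrsim K^2$ such fractions in $g_0'(I)$, and they are $(4K^2)^{-1}$-separated. The corresponding $z_1$ therefore fill a set of measure $\gtrsim1$. Averaging (24) over $t$ gives $K^{-1}(R/K)^{1/2}\lesssim K^{-2}R^\theta$. This says that $R^{k/(2k-1)}\lesssim R^\theta$, a contradiction. ∎

For example, the error can exceed $R^{3/5-\varepsilon}$ for a fixed $C^3$ body. The conjecture for $C^\infty$ bodies is not affected.

## 5. Conclusion and Future Work

We have determined the discrepancy exponent of planar regions with $C^\beta$ boundary for every $\beta>1$. The formula changes at $\beta=2$, which is where the scaling $\alpha=1/\beta$ becomes anisotropic enough for bending to matter.

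For $\beta>2$, our bounds differ by a factor $N^{o(1)}$, and we make no claim about the exact logarithmic order. The proof is also specific to the plane, since both the wave envelope estimate and the exponent in Step 3 depend on the dimension. Finding the exponent for smooth hypersurfaces is a natural next problem.
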